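\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\let\phi\varphi
\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Sh}{Sh}

\begin{document}

\title{On the number of colors in local defective colorings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A vertex coloring has defect $d$ if every vertex has at most $d$ neighbors of its own color. In a graph of maximum degree $\Delta$, a simple local algorithm achieves defect $\lfloor\Delta/k\rfloor$ with $k^2$ colors. Although $k$ colors always suffice, it has been an open problem whether local algorithms can avoid the quadratic loss. We prove that they cannot: for $\Delta$ large in terms of $k$, every deterministic algorithm using $k^2-1$ colors needs $\Omega(\log_\Delta n)$ rounds, even on trees. For three colors we determine the best defect up to an additive constant. The proof is a convex version of the level-by-level argument for shift graphs.
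\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We write $[q]=\{1,\ldots,q\}$ for the set of colors. The coordinates of a vector $v\in\RR^q$ are $v(1),\ldots,v(q)$, the all-ones vector is $\one$, and inequalities between vectors are meant coordinatewise.

\begin{definition}
A \emph{$d$-defective $q$-coloring} of a graph $G$ is a map $V(G)\to[q]$ under which every vertex has at most $d$ neighbors of its own color.
\end{definition}

Every graph of maximum degree $\Delta$ has a $\lfloor\Delta/q\rfloor$-defective $q$-coloring: take a coloring with the fewest monochromatic edges. We ask which colorings can be found locally, in Linial's model of distributed computing~\cite{Lin}. In this model the $n$ vertices know $n$ and $\Delta$ and have distinct identifiers, which we take from $[n]$. In each round they exchange messages of arbitrary length with their neighbors, and at the end each vertex outputs its own color.

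\begin{definition}
For integers $\Delta\geq3$ and $0\leq d<\Delta$, let $Q(\Delta,d)$ be the least $q$ such that some deterministic algorithm finds a $d$-defective $q$-coloring of every $n$-vertex graph of maximum degree at most $\Delta$ in $o(\log n)$ rounds. Here $\Delta$ is fixed and $n\to\infty$.
\end{definition}

By a theorem of Chang, Kopelowitz and Pettie~\cite{CKP}, one obtains the same number by asking for $O_\Delta(\log^*n)$ rounds.

Defective colorings entered distributed computing through the work of Barenboim, Elkin and Kuhn~\cite{BEK}, who used them to split a graph into parts of smaller degree on the way to a proper $(\Delta+1)$-coloring. They showed that
\begin{equation}\label{eq:upper}
Q(\Delta,\lfloor\Delta/k\rfloor)\leq k^2.
\end{equation}
The algorithm is short. Compute a proper $(\Delta+1)$-coloring and go through its classes twice, first in increasing and then in decreasing order. In each pass a vertex picks an element of $[k]$ that is least frequent among the neighbors already treated in that pass. Its color is the pair of its two choices.

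This uses $k^2$ colors where $k$ would do, and the loss compounds when the splitting is applied recursively. Whether it is necessary is a well-known open problem; see the monograph~\cite{BE} and, for the form considered here,~\cite{BBKOS}. To our knowledge, all earlier lower bounds are linear in $\Delta/d$. The results of Balliu, Brandt, Kuhn and Olivetti~\cite{BBKO} give $Q(\Delta,d)>\Delta/(d+1)$. Balliu, Hirvonen, Lenzen, Olivetti and Suomela~\cite{BHLOS} showed that two colors cannot achieve defect $\Delta-2$, while three colors achieve defect $2\Delta/3+O(1)$. Even for three colors a gap remained, the best lower bound being that of Balliu, Brandt, Kuhn, Olivetti and Saarhelo~\cite{BBKOS}, who excluded defect $(\Delta-3)/2$. We show that \eqref{eq:upper} is an equality for large $\Delta$, and that $2\Delta/3$ is the threshold for three colors.

Our starting point is the shift graph argument that Pudl\'ak, R\"odl and Sales~\cite[Section~4]{PRS} use to bound Ramsey numbers. A coloring of the arc graph $\partial G$ yields a coloring of $G$ with exponentially more colors, a fact going back to Harner and Entringer~\cite{HE}. By repeating this step one removes the levels of a shift graph one by one, until only a complete graph is left. In distributed computing the same idea appears as round elimination~\cite{Lin,Br}. We also remove one level at a time, but what we record is a polytope in the fixed space $\RR^q$ rather than a set of colors. These polytopes satisfy an inequality that survives each step without any loss.

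Several other ingredients are borrowed. Building a tree from games played on the edges at its center is the method of Marks~\cite{Marks}, and we handle identifiers with a graph of large girth as in~\cite{BCGGRV}. Our inequality is a form of Fulkerson's anti-blocking duality~\cite{Ful}, and was suggested by Kitaev's bound for coin flipping (see~\cite{ABDR}). The potential function is of the kind introduced by Erd\H{o}s and Selfridge~\cite{ES}.

The results are stated in Section~\ref{sec:results}, and the inequality is proved in Section~\ref{sec:product}. Sections~\ref{sec:main},~\ref{sec:three} and~\ref{sec:shift} contain the proofs of the three theorems. Section~\ref{sec:remarks} lists some questions that we leave open.

\section{Definitions and results}\label{sec:results}

\subsection{Defective colorings}

Our main result says that a local algorithm with $q$ colors cannot bring the defect noticeably below $\Delta/\sqrt q$.

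\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $\Delta\geq3$, $q\geq2$ and
\[
0\leq d\leq\frac{\Delta}{\sqrt q}-3\sqrt{\Delta\ln q}.
\]
Then every deterministic algorithm that finds a $d$-defective $q$-coloring of all $n$-vertex trees of maximum degree at most $\Delta$ needs at least $c\log_\Delta n-2$ rounds.
\end{theorem}

\begin{corollary}\label{cor:Q}
If $k\geq2$ and $\Delta\geq72k^6\ln k$, then $Q(\Delta,\lfloor\Delta/k\rfloor)=k^2$. Moreover, for all $\Delta\geq 3$ and $0\leq d<\Delta$,
\begin{equation}\label{eq:Q}
\left(\frac{\Delta}{d+3\sqrt{\Delta\ln(\Delta+1)}}\right)^{2}\leq Q(\Delta,d)\leq\min\left\{\left\lceil\frac{\Delta+1}{d+1}\right\rceil^2,\ \Delta+1\right\}.
\end{equation}
\end{corollary}

\begin{proof}
The upper bounds come from \eqref{eq:upper} and from proper $(\Delta+1)$-coloring. For $q=k^2-1$ we have $\Delta/\sqrt q\geq\Delta/k+\Delta/(2k^3)$, and the assumption on $\Delta$ gives $3\sqrt{\Delta\ln q}\leq\Delta/(2k^3)$. So Theorem~\ref{thm:main} excludes $k^2-1$ colors. For $q=Q(\Delta,d)$ we have $2\leq q\leq\Delta+1$, and the theorem gives $d>\Delta/\sqrt q-3\sqrt{\Delta\ln q}$. This implies the lower bound in~\eqref{eq:Q}.
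\end{proof}

Thus $Q(\Delta,d)=(1+o(1))(\Delta/d)^2$ whenever $d/\sqrt{\Delta\ln\Delta}\to\infty$ and $d=o(\Delta)$. For every $d$, the two sides of \eqref{eq:Q} differ by a factor of $O(\log\Delta)$.

When $q$ is not a square, the constant $1/\sqrt q$ need not be optimal. For three colors a separate argument matches the algorithm of~\cite{BHLOS} up to an additive constant.

\begin{theorem}\label{thm:three}
The conclusion of Theorem~\ref{thm:main} also holds for $q=3$ and $0\leq d\leq\lfloor2\Delta/3\rfloor-3$.
\end{theorem}

\begin{remark}
For locally checkable problems, the deterministic complexity on $n$ vertices is at most the randomized complexity on $2^{n^2}$ vertices~\cite{CKP}. Hence both theorems give a lower bound of $\Omega(\log_\Delta\log n)$ rounds on forests for randomized algorithms that fail with probability at most $1/n$.
\end{remark}

\subsection{Branching shift graphs}

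The same quadratic loss occurs when a digraph of out-degree $\beta$ is colored properly by an algorithm that looks only along outgoing arcs. Such algorithms correspond to colorings of the following graphs.

\begin{definition}
A \emph{$(\beta,N)$-tree of depth $t$} is a complete ordered $\beta$-ary tree of depth $t$ with vertex labels from $[N]$, in which no vertex has the same label as its parent. These trees are the vertices of the \emph{branching shift graph} $\Sh_\beta(N,t)$. For every $(\beta,N)$-tree of depth $t+1$, we join its truncation to depth $t$ to each of the $\beta$ subtrees rooted at the children of its root.
\end{definition}

For $\beta=1$ this is the iterated arc graph $\partial^tK_N$, which is $3$-colorable once $t$ is large~\cite{Pol}. For general $\beta$, Linial's color reduction~\cite{Lin} gives $\chi(\Sh_\beta(N,t))=O(\beta^2)$ once $t$ is large. The exponent cannot be improved, however large $t$ is.

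\begin{theorem}\label{thm:shift}
If $\beta\geq2$ and $N\geq\beta^2$, then for every $t\geq0$,
\[
\chi(\Sh_\beta(N,t))>\frac{\beta^2}{8\ln^2\beta}.
\]
\end{theorem}

\section{A product inequality}\label{sec:product}

A \emph{corner} is a nonempty convex polytope $K\subseteq\RR^q_{\geq0}$ such that $v\in K$ and $0\leq w\leq v$ imply $w\in K$. The intersection of finitely many corners is a corner, and so is the convex hull of their union. Put $h_K(\pi)=\max_{v\in K}\ip{\pi}{v}$. Let $\pi^+$ be obtained from $\pi$ by replacing its negative coordinates with zeros. For every corner $K$ we have
\begin{equation}\label{eq:plus}
h_K(\pi^+)=h_K(\pi)\geq0.
\end{equation}

\begin{lemma}\label{lem:corner}
Let $K,K_1,\ldots,K_m$ be corners.
\begin{enumerate}
\item[(i)] If $p>0$ and $p\one\notin K$, then $h_K(\pi)<p$ for some probability vector $\pi$.
\item[(ii)] If $K=\bigcap_jK_j$ and $\pi\geq0$, then there are $\pi_1,\ldots,\pi_m\geq0$ with $\sum_j\pi_j\geq\pi$ and $\sum_jh_{K_j}(\pi_j)\leq h_K(\pi)$.
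\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take $\rho$ with $h_K(\rho)<\ip{\rho}{p\one}$. By \eqref{eq:plus} the same inequality holds for $\rho^+$. In particular $\rho^+\neq0$, and we normalize it.

For (ii), write $K_j=\{v:A_jv\leq b_j\}$. Linear programming duality gives vectors $y_j\geq0$ with $\sum_jA_j^{\mathsf T}y_j=\pi$ and $\sum_j\ip{y_j}{b_j}=h_K(\pi)$. The vectors $\rho_j=A_j^{\mathsf T}y_j$ satisfy $h_{K_j}(\rho_j)\leq\ip{y_j}{b_j}$, so by \eqref{eq:plus} we may take $\pi_j=\rho_j^+$.
\end{proof}

Consider now two disjoint finite rooted trees, all of whose leaves have depth $R$. We call their nodes \emph{states} and write $\partial s$ for the set of children of a state $s$. A \emph{pair} $(s,s')$ consists of two states of the same depth, one from each tree, in either order. Suppose that every pair of leaves has a color $\phi(s,s')\in[q]$. We assume no relation between $\phi(s,s')$ and $\phi(s',s)$.

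Fix $0<\eta<1$. For a pair of leaves define $u_{s,s'}\in\RR^q$ by
\begin{equation}\label{eq:leaf}
u_{s,s'}(z)=\begin{cases}
1&\text{if }z=\phi(s,s')=\phi(s',s),\\
\eta&\text{if }z=\phi(s,s')\neq\phi(s',s),\\
1/\eta&\text{if }z\neq\phi(s,s'),
\end{cases}
\end{equation}
and let $P(s,s')=\{v:0\leq v\leq u_{s,s'}\}$. For all other pairs define, by downward induction on the depth,
\begin{equation}\label{eq:rec}
P(s,s')=\bigcap_{r\in\partial s}\conv\bigcup_{r'\in\partial s'}P(r,r').
\end{equation}
All these sets are corners. In our applications $s$ and $s'$ describe the surroundings of two adjacent vertices. Informally, $v\in P(s,s')$ means that the second vertex can promise to match the color $z$ of the first with probability about $v(z)$.

\begin{proposition}\label{prop:product}
For every pair $(s,s')$ and all $\pi,\pi'\geq0$,
\[
\ip{\pi}{\pi'}\leq h_{P(s,s')}(\pi)\,h_{P(s',s)}(\pi').
\]
\end{proposition}

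\begin{proof}
We use downward induction on the depth. For a pair of leaves, \eqref{eq:leaf} gives $u_{s,s'}(z)u_{s',s}(z)\geq1$ for every $z$. Hence $\ip{\pi}{u_{s,s'}}\ip{\pi'}{u_{s',s}}\geq\ip{\pi}{\pi'}$, as required.

For any other pair, let $r$ range over $\partial s$ and $r'$ over $\partial s'$, and put
\[
K_r=\conv\bigcup_{r'}P(r,r'),\qquad K'_{r'}=\conv\bigcup_{r}P(r',r).
\]
Apply Lemma~\ref{lem:corner}(ii) to $\pi$ and $P(s,s')=\bigcap_rK_r$, obtaining vectors $\pi_r$. Apply it also to $\pi'$ and $P(s',s)=\bigcap_{r'}K'_{r'}$, obtaining vectors $\pi'_{r'}$. By the induction hypothesis,
\begin{align*}
\ip{\pi}{\pi'}\leq\sum_{r,r'}\ip{\pi_r}{\pi'_{r'}}
&\leq\sum_{r,r'}h_{P(r,r')}(\pi_r)\,h_{P(r',r)}(\pi'_{r'})\\
&\leq\sum_rh_{K_r}(\pi_r)\sum_{r'}h_{K'_{r'}}(\pi'_{r'})
\leq h_{P(s,s')}(\pi)\,h_{P(s',s)}(\pi').\qedhere
\end{align*}
\end{proof}

To turn the convex hulls in \eqref{eq:rec} into actual choices we use the following observation.

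\begin{lemma}\label{lem:round}
Let $\Psi(v_1,\ldots,v_m)$ be a real function that is affine in each $v_i\in\RR^q$ separately. If $v_i\in\conv X_i$ for all $i$, then there are $w_i\in X_i$ with $\Psi(w_1,\ldots,w_m)\leq\Psi(v_1,\ldots,v_m)$.
\end{lemma}

\begin{proof}
With the other arguments fixed, the value at $v_i$ is an average of values at points of $X_i$. So we can replace the arguments one at a time without increasing $\Psi$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We first pass from algorithms to labeled trees. Fix $\Delta\geq3$. A \emph{label graph} is a finite $D$-regular graph $H$ with $D\geq64\Delta^3$, all of whose adjacency eigenvalues are at least $-2\sqrt D$.

An \emph{$H$-ball of radius $R$} is a ball of radius $R$ in the $\Delta$-regular tree, with its vertices labeled by vertices of $H$. We require that adjacent vertices have adjacent labels, and that the neighbors of each vertex have distinct labels. Labeled trees are considered up to isomorphism.

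A \emph{$q$-rule of radius $R\geq1$} assigns a color from $[q]$ to each $H$-ball of radius $R$. In an $H$-ball of radius $R+1$, such a rule colors the center and its $\Delta$ neighbors. The \emph{defect} of the rule is the maximum, over all these balls, of the number of neighbors that receive the color of the center.

\begin{lemma}\label{lem:transfer}
Suppose that for every label graph, every $q$-rule has defect greater than $d$. Then every deterministic algorithm for $d$-defective $q$-coloring of $n$-vertex trees of maximum degree at most $\Delta$ needs at least $c\log_\Delta n-2$ rounds, where $c>0$ is absolute.
\end{lemma}

\begin{proof}
We use two known theorems. By Linnik's theorem~\cite[Chapter~18]{IK}, for every $M\geq2$ there is a prime congruent to $1$ modulo $M$ that is at most $M^L$, where $L$ is absolute. By the theorem of Lubotzky, Phillips and Sarnak~\cite{LPS}, if $\ell<m$ are primes congruent to $1$ modulo $4$ and $\ell$ is a square modulo $m$, then there is an $(\ell+1)$-regular graph on $m(m^2-1)/2$ vertices, with girth at least $2\log_\ell m$ and no eigenvalue below $-2\sqrt\ell$.

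Let the algorithm run in $T$ rounds and put $R=T+1$. Using Linnik's theorem, choose primes $\ell\equiv1\pmod{64\Delta^3}$ and $m\equiv1\pmod{4\ell^{R+1}}$. By quadratic reciprocity $\ell$ is a square modulo $m$. We obtain a label graph $H$ of girth greater than $2R+2$ with at most $\Delta^{C(R+1)}$ vertices, where $C$ is absolute.

Suppose that $n\geq\Delta^{C(R+1)}$, and regard $V(H)$ as a subset of $[n]$. The labels along a path in an $H$-ball form a non-backtracking walk in $H$. By the girth condition, all labels in an $H$-ball of radius $R+1$ are therefore distinct. Attaching a path that carries the unused identifiers to one leaf turns the ball into a legal input. This does not change the balls of radius $R$ around the center and its neighbors.

If port numbers are needed, let every vertex order its neighbors by identifier. The output of a vertex then depends only on its labeled ball of radius $R$. So the algorithm defines a $q$-rule of defect at most $d$, a contradiction. Hence $n<\Delta^{C(T+2)}$.
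\end{proof}

The eigenvalue condition is used only through the next lemma.

\begin{lemma}\label{lem:spectral}
Let a probability vector $\pi_a\in\RR^k$ be given for every vertex $a$ of a label graph $H$. Then the average of $\ip{\pi_a}{\pi_b}$ over the edges $ab$ of $H$ is at least $1/k-2/\sqrt D$.
\end{lemma}

\begin{proof}
Write $\mathbb E$ for the average over $V(H)$. Splitting a function $f\colon V(H)\to\RR$ into a constant and a function of mean zero shows that the average of $f(a)f(b)$ over the edges is at least $(\mathbb Ef)^2-(2/\sqrt D)\,\mathbb Ef^2$. Sum this over the $k$ coordinates of $a\mapsto\pi_a$, and use $\|\mathbb E\pi_a\|_2^2\geq1/k$ and $\|\pi_a\|_2^2\leq1$.
\end{proof}

Next we describe the two sides of an edge. Let $ab\in E(H)$. An \emph{$(a,b)$-branch of depth $t$} is a complete $(\Delta-1)$-ary tree of depth $t$, labeled by vertices of $H$, whose root has label $a$. The children of a vertex must have distinct labels, adjacent to the label of that vertex and different from the label of its parent. For the root, $b$ plays the role of the parent's label.

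The $(a,b)$-branches of depth at most $R$ are the states of a tree, in which $\partial s$ consists of all extensions of $s$ by one level. The $(b,a)$-branches form a second such tree. Given leaves $s$ and $s'$ of these two trees, join the roots of the two branches by an edge. The result contains the balls of radius $R$ around both roots. For a given rule of radius $R$, let $\phi(s,s')$ be the color of the root of $s$, and let $\phi(s',s)$ be the color of the root of $s'$. This puts every edge of $H$ into the setting of Section~\ref{sec:product}. We write $P(a,b)$ and $P(b,a)$ for the two corners at depth $0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:transfer} it suffices to fix a label graph $H$ and a $q$-rule of radius $R$, and to show that its defect exceeds $d$. Put
\[
\eta=\sqrt{\frac{\ln q}{\Delta}},\qquad p=\frac1{\sqrt q}-\frac\eta4,
\]
and define the corners with this $\eta$. Since $d\geq0$, we have $3\eta\leq1/\sqrt q$. In particular $p>0$ and $\Delta\geq9q\ln q\geq q+1$. Also
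\begin{equation}\label{eq:gap}
\frac1q-p^2\geq\frac{\eta}{4\sqrt q}\geq\frac{3\eta^2}{4}\geq\frac{3\ln2}{4\Delta}>\frac1{2\Delta}.
\end{equation}

\smallskip\noindent\emph{Choosing the center.}
We claim that some $a\in V(H)$ satisfies
\begin{equation}\label{eq:rich}
p\one\in\conv\bigcup_{b\in N(a)\setminus Z}P(a,b)\qquad\text{for every }Z\subseteq N(a)\text{ with }|Z|\leq\Delta^2,
\end{equation}
where $N(a)$ is the neighborhood of $a$ in $H$. Suppose not. By Lemma~\ref{lem:corner}(i), every $a$ has a set $Z_a$ of at most $\Delta^2$ neighbors and a probability vector $\pi_a$ such that $h_{P(a,b)}(\pi_a)<p$ for all $b\in N(a)\setminus Z_a$. If $ab$ is an edge with $b\notin Z_a$ and $a\notin Z_b$, then Proposition~\ref{prop:product} gives $\ip{\pi_a}{\pi_b}<p^2$. The other edges form a fraction of at most $2\Delta^2/D$ of all edges, and on them $\ip{\pi_a}{\pi_b}\leq1$. Lemma~\ref{lem:spectral} now yields
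\[
\frac1q-p^2\leq\frac2{\sqrt D}+\frac{2\Delta^2}{D}\leq\frac1{4\Delta}+\frac1{32\Delta},
\]
which contradicts \eqref{eq:gap}.

Fix $a$ as in \eqref{eq:rich}. Applying Carath\'eodory's theorem $\Delta$ times, we find disjoint sets $N_1,\ldots,N_\Delta\subseteq N(a)$, each of size at most $q+1\leq\Delta$, such that
\begin{equation}\label{eq:groups}
p\one\in\conv\bigcup_{b\in N_i}P(a,b)\qquad\text{for every }i\in[\Delta].
\end{equation}

\smallskip\noindent\emph{Building the ball.}
We construct an $H$-ball level by level. Its center $o$ has label $a$, and the neighbors of $o$ are $o_1,\ldots,o_\Delta$. Let
\[
\Psi(v_1,\ldots,v_\Delta)=\sum_{z\in[q]}\prod_{i=1}^\Delta\bigl(1-\eta v_i(z)\bigr),
\]
which is affine in each argument. At stage $t$, for $0\leq t\leq R$, the ball has radius $t+1$. Delete the edge $oo_i$, and let $s_i$ and $s_i'$ be the resulting branches of depth $t$ rooted at $o$ and $o_i$, respectively. We maintain vectors $v_1,\ldots,v_\Delta$ with
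\begin{equation}\label{eq:inv}
v_i\in P(s_i,s_i')\quad\text{for all }i,\qquad\Psi(v_1,\ldots,v_\Delta)\leq q(1-\eta p)^\Delta.
\end{equation}

For stage $0$, apply Lemma~\ref{lem:round} to \eqref{eq:groups}. It gives $b_i\in N_i$ and $v_i\in P(a,b_i)$ with the required bound on $\Psi$. The $b_i$ are distinct, and we give $o_i$ the label $b_i$.

Suppose that stage $t<R$ is complete. As the ball has radius $t+1$, it already contains the extension $r_i\in\partial s_i$ of every $s_i$. By \eqref{eq:rec},
\[
v_i\in\conv\bigcup_{r'\in\partial s_i'}P(r_i,r').
\]
Lemma~\ref{lem:round} gives $r_i'\in\partial s_i'$ and $w_i\in P(r_i,r_i')$ with $\Psi(w_1,\ldots,w_\Delta)\leq\Psi(v_1,\ldots,v_\Delta)$. Extend the branch at each $o_i$ to $r_i'$, and replace $v_i$ by $w_i$. These branches are disjoint, so we get an $H$-ball of radius $t+2$ for which \eqref{eq:inv} holds.

\smallskip\noindent\emph{Counting the neighbors.}
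After stage $R$, let $x$ be the color of $o$, and let $d'$ be the number of neighbors of $o$ with color $x$. By \eqref{eq:leaf}, we have $v_i(x)\leq1$ if $o_i$ has color $x$, and $v_i(x)\leq\eta$ otherwise. Thus
\[
\sigma:=\sum_iv_i(x)\leq d'+\eta\Delta.
\]
All coordinates of the $v_i$ are at most $1/\eta$, so every term of $\Psi$ is nonnegative. We keep only the term $z=x$ and use that $1-y\geq\exp(-y/(1-\eta))$ for $0\leq y\leq\eta$. Then \eqref{eq:inv} gives
\[
\exp\left(-\frac{\eta\sigma}{1-\eta}\right)\leq\Psi(v_1,\ldots,v_\Delta)\leq qe^{-\eta p\Delta}=e^{-\eta(p-\eta)\Delta}.
\]
Hence $\sigma\geq(1-\eta)(p-\eta)\Delta\geq(p-\eta-\eta p)\Delta$. Since $p<1/\sqrt2<3/4$, we conclude that
\[
d'\geq(p-2\eta-\eta p)\Delta=\frac{\Delta}{\sqrt q}-\left(\frac94+p\right)\eta\Delta>\frac\Delta{\sqrt q}-3\sqrt{\Delta\ln q}\geq d.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:three}}\label{sec:three}

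For three colors we can work directly with games. Fix a label graph $H$ and a $3$-rule of radius $R$. On every edge $ab$ of $H$ we define a game between two players, named $a$ and $b$. Player $a$ builds an $(a,b)$-branch and player $b$ builds a $(b,a)$-branch. They start at depth $0$ and alternately add one level, until both branches have depth $R$. For each edge we fix arbitrarily who moves first. At the end, each player receives the color that the rule gives to the root of that player's branch. The game is finite and has perfect information, so every winning condition is determined.

In a given position, a player can \emph{block} the color $z$ if that player can force the opponent's color to differ from $z$. A player can \emph{guard} $z$ if that player can force the following: if the opponent receives $z$, then both receive $z$. If $b$ cannot guard $z$, then $a$ can force that $a$ receives $z$ and $b$ does not. Therefore
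\begin{equation}\label{eq:guard}
\text{if one player cannot block }z\text{, then the other can guard }z.
\end{equation}

A player \emph{covers} a singleton $\{z\}$ if that player can guard $z$ in the initial position. A player \emph{covers} a set $S$ of two colors if that player can force the play to reach a position where they can block one color of $S$ and can also guard the other. The blocking and guarding strategies may be different.

\begin{lemma}\label{lem:cover}
Let $S$ consist of one or two colors. If neither player can block a color of $S$ in the initial position, then one of the players covers $S$.
\end{lemma}

\begin{proof}
For $|S|=1$ this follows from \eqref{eq:guard}. Let $|S|=2$, and call a position \emph{calm} if neither player can block a color of $S$. The initial position is calm. A final position is not, because each player's color differs from some color of $S$.

Declare the loser to be the player who first moves to a position that is not calm. Say that $b$ has a winning strategy, and consider the position just after $a$ has lost. Here $a$ cannot block a color of $S$, since otherwise $a$ could have blocked it before making the last move. Hence $b$ can block a color of $S$, and by \eqref{eq:guard} $b$ can guard the other.
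\end{proof}

Distinct neighbors $b_1,\ldots,b_\Delta$ of $a$ can play their games against $a$ simultaneously, as in Section~\ref{sec:main}. Start with the ball of radius $1$ with center labeled $a$ and leaves labeled $b_1,\ldots,b_\Delta$. The ball of radius $t$ determines the first $t$ moves of $a$ in each of the games. So every $b_i$ can make its $t$-th move, whoever moves first, and these moves form the next level of the ball. We end with an $H$-ball of radius $R+1$. In every game, $a$ receives the color of its center.

\begin{proof}[Proof of Theorem~\ref{thm:three}]
By Lemma~\ref{lem:transfer} it suffices to show that the rule has defect at least $\lfloor2\Delta/3\rfloor-2$.

For $a\in V(H)$, let $I(a)$ be the set of colors that at most two neighbors of $a$ can block in the initial position of their games against $a$. This set is nonempty. Otherwise three distinct neighbors could block the three colors simultaneously, and the center would have no color. If $|I(a)|=3$, let $\cS(a)$ consist of the three pairs of colors. Otherwise let $\cS(a)=\{I(a)\}$.

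We claim that for some $a$, every $S\in\cS(a)$ is covered by at least $\Delta$ neighbors in their games against $a$. Suppose that, on the contrary, every $a$ has a set $S_a\in\cS(a)$ covered by fewer neighbors. Partition $V(H)$ into at most nine classes according to $(I(a),S_a)$. Let $ab$ be an edge inside a class and put $S=S_a=S_b$. By Lemma~\ref{lem:cover}, one of its ends either covers $S$ or can initially block a color of $S$. Charge the edge to the other end. Since $S_a\subseteq I(a)$, a vertex $a$ is charged at most $(\Delta-1)+4$ times. So at most a fraction $2(\Delta+3)/D$ of the edges lie inside classes. By Lemma~\ref{lem:spectral}, applied to standard basis vectors of $\RR^9$, this fraction is at least $1/9-2/\sqrt D$. This is impossible for $D\geq64\Delta^3$ and $\Delta\geq3$, and the claim follows.

Fix such a vertex $a$. For each color outside $I(a)$, choose a different neighbor of $a$ that can block it, and appoint this neighbor as the \emph{blocker} of that color. Choose further distinct neighbors until there are $\Delta$ in all. We assign each of them a set in $\cS(a)$ that it covers, using the sets as evenly as possible. The claim guarantees that there are enough neighbors for this.

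Now play the $\Delta$ games simultaneously. Blockers block their colors, and a neighbor assigned a singleton guards it. A neighbor assigned a pair first forces a position where it can block one color $y$ of the pair and can guard the other color $z$. If $y$ has no blocker yet, this neighbor becomes the blocker of $y$. Otherwise it guards $z$. Ties between neighbors are broken arbitrarily.

Let $x$ be the color of the center. The color $x$ has no blocker, so $x\in I(a)$ and there are at most two blockers. Every other neighbor whose set contains $x$ must have guarded $x$, and therefore has color $x$. If $|I(a)|\leq2$, there are at least $\Delta-2$ such neighbors. If $|I(a)|=3$, there are at least $\Delta-\lceil\Delta/3\rceil-2=\lfloor2\Delta/3\rfloor-2$.
\end{proof}

\section{Proof of Theorem \ref{thm:shift}}\label{sec:shift}

In a branching shift graph the color of a vertex depends only on its own state. This will allow us to take $\eta$ arbitrarily small.

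\begin{proof}[Proof of Theorem~\ref{thm:shift}]
Let $q=\lfloor\beta^2/(8\ln^2\beta)\rfloor$. The graph has an edge, so we may assume that $q\geq2$. Suppose that $\psi$ is a proper $q$-coloring of $\Sh_\beta(N,t)$, and put $p=1/\sqrt{2q}$. Then $N\geq2q$ and $p\beta\geq2\ln\beta\geq\ln q$. Hence $q(1-p)^\beta<1$, and we can fix $0<\eta<1$ with
\begin{equation}\label{eq:eta}
q(1-p)^\beta<(1-\eta)^\beta.
\end{equation}

For $a\in[N]$, the $(\beta,N)$-trees of depth at most $t$ with root label $a$ are the states of a tree, where $\partial s$ consists of the extensions of $s$ by one level. For distinct $a,b\in[N]$, define the corners of Section~\ref{sec:product} with $R=t$ and $\phi(s,s')=\psi(s)$. As before, write $P(a,b)$ for the corner at depth $0$.

Some $a\in[N]$ satisfies
\begin{equation}\label{eq:start}
p\one\in\conv\bigcup_{b\neq a}P(a,b).
\end{equation}
Otherwise Lemma~\ref{lem:corner}(i) and Proposition~\ref{prop:product} give probability vectors $\pi_1,\ldots,\pi_N$ with $\ip{\pi_a}{\pi_b}<p^2$ for all $a\neq b$. This leads to the contradiction
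\[
\frac{N^2}{q}\leq\Bigl\|\sum_a\pi_a\Bigr\|_2^2<N+\frac{N^2}{2q}\leq\frac{N^2}q.
\]

For a state $s$, let $C(s)$ be the set of colors of its extensions to depth $t$. Then
\begin{equation}\label{eq:one}
v(z)\leq1\qquad\text{whenever }v\in P(s,s')\text{ and }z\in C(s).
\end{equation}
For leaves this follows from \eqref{eq:leaf}. For other states it follows by downward induction from \eqref{eq:rec}, on choosing $r\in\partial s$ with $z\in C(r)$. Put
\[
\Psi_s(v_1,\ldots,v_\beta)=\sum_{z\in C(s)}\prod_{i=1}^\beta\bigl(1-v_i(z)\bigr).
\]

We build a $(\beta,N)$-tree whose root has the label $a$ from \eqref{eq:start}. At stage $j$, for $0\leq j\leq t$, it has depth $j+1$. Let $s$ be its truncation to depth $j$, and let $s_1',\ldots,s_\beta'$ be the subtrees rooted at the children of the root. We maintain vectors $v_i\in P(s,s_i')$ with
\[
\Psi_s(v_1,\ldots,v_\beta)\leq q(1-p)^\beta.
\]
Stage $0$ is given by \eqref{eq:start} and Lemma~\ref{lem:round}. At stage $j<t$, the whole tree is a state $r\in\partial s$. We have $C(r)\subseteq C(s)$, and by \eqref{eq:one} all terms of $\Psi_s(v_1,\ldots,v_\beta)$ are nonnegative. Hence $\Psi_r(v_1,\ldots,v_\beta)\leq\Psi_s(v_1,\ldots,v_\beta)$. By \eqref{eq:rec} and Lemma~\ref{lem:round}, we can choose $r_i'\in\partial s_i'$ and new vectors in $P(r,r_i')$ without increasing $\Psi_r$. This completes stage $j+1$.

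After stage $t$ we have $C(s)=\{x\}$, where $x=\psi(s)$. Every $s_i'$ is adjacent to $s$, so $\psi(s_i')\neq x$, and \eqref{eq:leaf} gives $v_i(x)\leq\eta$. Thus $\Psi_s(v_1,\ldots,v_\beta)\geq(1-\eta)^\beta$, which contradicts~\eqref{eq:eta}.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\subsection{Small defect}
For $d\leq\sqrt\Delta$ the bounds in \eqref{eq:Q} leave a logarithmic gap. It comes from summing over all colors in the potential $\Psi$, which is also the source of the logarithms in Theorem~\ref{thm:shift}.

\begin{problem}
Is $Q(\Delta,\lfloor\sqrt\Delta\rfloor)=\Omega(\Delta)$?
\end{problem}

\subsection{A fixed number of colors}
Let $\gamma_q$ be the infimum of all $\gamma$ such that $q$ colors achieve defect $\gamma\Delta$ in $o(\log n)$ rounds for all large $\Delta$. We have shown that $\gamma_q\geq1/\sqrt q$, with equality when $q$ is a square, and that $\gamma_3=2/3$. By~\cite{BHLOS} we have $\gamma_2=1$.

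\begin{problem}
Determine $\gamma_q$ when $q\geq5$ is not a square.
\end{problem}

\subsection{Graphs generated by functions}
The infinite $(\beta,N)$-trees form a compact space, on which passing to a child of the root gives $\beta$ continuous maps. The root label is a proper continuous coloring of the graph generated by these maps. A continuous coloring depends on finitely many levels only. So for $N\geq\beta^2$, Theorem~\ref{thm:shift} shows that every proper continuous coloring uses more than $\beta^2/(8\ln^2\beta)$ colors.

Kechris, Solecki and Todorcevic~\cite{KST} asked whether a graph generated by $\beta$ Borel functions has Borel chromatic number at most $2\beta+1$ whenever this number is finite. The example above refutes the continuous analogue. Our induction needs a last level to start from, and it does not answer the Borel question.

\begin{problem}
Does the bound of Theorem~\ref{thm:shift} hold, up to a constant factor, for Borel colorings of infinite $(\beta,N)$-trees?
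\end{problem}

\begin{thebibliography}{99}

\bibitem{ABDR} A.~Ambainis, H.~Buhrman, Y.~Dodis and H.~R\"ohrig, \emph{Multiparty quantum coin flipping}, Proc.\ IEEE Conference on Computational Complexity, 2004.

\bibitem{BBKO} A.~Balliu, S.~Brandt, F.~Kuhn and D.~Olivetti, \emph{Distributed $\Delta$-coloring plays hide-and-seek}, Proc.\ STOC, 2022.

\bibitem{BBKOS} A.~Balliu, S.~Brandt, F.~Kuhn, D.~Olivetti and J.~Saarhelo, \emph{Towards fully automatic distributed lower bounds}, Proc.\ DISC, 2025.

\bibitem{BHLOS} A.~Balliu, J.~Hirvonen, C.~Lenzen, D.~Olivetti and J.~Suomela, \emph{Locality of not-so-weak coloring}, Proc.\ SIROCCO, 2019.

\bibitem{BE} L.~Barenboim and M.~Elkin, \emph{Distributed graph coloring: fundamentals and recent developments}, Morgan \& Claypool, 2013.

\bibitem{BEK} L.~Barenboim, M.~Elkin and F.~Kuhn, \emph{Distributed $(\Delta+1)$-coloring in linear (in $\Delta$) time}, SIAM J.\ Comput.\ \textbf{43} (2014), 72--95.

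\bibitem{Br} S.~Brandt, \emph{An automatic speedup theorem for distributed problems}, Proc.\ PODC, 2019.

\bibitem{BCGGRV} S.~Brandt, Y.-J.~Chang, J.~Greb\'ik, C.~Grunau, V.~Rozho\v{n} and Z.~Vidny\'anszky, \emph{Local problems on trees from the perspectives of distributed algorithms, finitary factors, and descriptive combinatorics}, Proc.\ ITCS, 2022.

\bibitem{CKP} Y.-J.~Chang, T.~Kopelowitz and S.~Pettie, \emph{An exponential separation between randomized and deterministic complexity in the LOCAL model}, SIAM J.\ Comput.\ \textbf{48} (2019), 122--143.

\bibitem{ES} P.~Erd\H{o}s and J.~L.~Selfridge, \emph{On a combinatorial game}, J.\ Combin.\ Theory Ser.~A \textbf{14} (1973), 298--301.

\bibitem{Ful} D.~R.~Fulkerson, \emph{Anti-blocking polyhedra}, J.\ Combin.\ Theory Ser.~B \textbf{12} (1972), 50--71.

\bibitem{HE} C.~C.~Harner and R.~C.~Entringer, \emph{Arc colorings of digraphs}, J.\ Combin.\ Theory Ser.~B \textbf{13} (1972), 219--225.

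\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, American Mathematical Society, 2004.

\bibitem{KST} A.~S.~Kechris, S.~Solecki and S.~Todorcevic, \emph{Borel chromatic numbers}, Adv.\ Math.\ \textbf{141} (1999), 1--44.

\bibitem{Lin} N.~Linial, \emph{Locality in distributed graph algorithms}, SIAM J.\ Comput.\ \textbf{21} (1992), 193--201.

\bibitem{LPS} A.~Lubotzky, R.~Phillips and P.~Sarnak, \emph{Ramanujan graphs}, Combinatorica \textbf{8} (1988), 261--277.

\bibitem{Marks} A.~S.~Marks, \emph{A determinacy approach to Borel combinatorics}, J.\ Amer.\ Math.\ Soc.\ \textbf{29} (2016), 579--600.

\bibitem{Pol} S.~Poljak, \emph{Coloring digraphs by iterated antichains}, Comment.\ Math.\ Univ.\ Carolin.\ \textbf{32} (1991), 209--212.

\bibitem{PRS} P.~Pudl\'ak, V.~R\"odl and M.~Sales, \emph{On the Ramsey numbers of daisies I}, arXiv preprint, 2022.

\end{thebibliography}

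\end{document}
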